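\documentclass[a4paper,oneside,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\Out}{\mathrm{Out}(F_N)}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\Mc}{\mathrm{Mc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\A}{\mathcal{A}}

\title{A uniform version of Handel and Mosher's alternative for subgroups of $\Out$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H\subseteq\Out$ be a subgroup which is not virtually cyclic and does not virtually fix the conjugacy class of a proper free factor. We prove that, for every generating set of $H$, two words of length bounded in terms of $N$ alone are fully irreducible and generate a free group of rank two. Along the way, we prove that the action of $\Out$ on the free factor complex is acylindrical.
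\end{abstract}

\section*{Introduction}

Let $F_N$ be a free group of rank $N\ge 3$. An element of $\Out$ is \emph{fully irreducible} if it has no periodic conjugacy class of (nontrivial) proper free factors. A subgroup of $\Out$ with no finite orbit of such conjugacy classes contains a fully irreducible element, and unless it is virtually cyclic, it contains two that generate a free group. This was proved by Handel and Mosher for finitely generated subgroups \cite{HM09}, and by Horbez in general \cite{Hor16}. We show that these elements can be found in a ball whose radius depends neither on the subgroup nor on its generators. Let $\IA$ denote the kernel of $\Out\to\mathrm{GL}_N(\mathbb Z/3\mathbb Z)$.

\begin{theo}\label{main}
For every $N\ge 3$ there is a number $K$ such that, for every (possibly infinite) subset $S\subseteq\Out$, the group $H=\langle S\rangle$ satisfies one of the following.
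\begin{itemize}
\item Two elements of $S$-length at most $K$ generate a rank two free group, all of whose nontrivial elements are fully irreducible.
\item $H$ is virtually cyclic, and contains a fully irreducible element of $S$-length at most $K$.
\item $H\cap\IA$ fixes the conjugacy class of a proper free factor of $F_N$.
\end{itemize}
\end{theo}

In the first case, the exponential growth rate of $H$ is therefore at least $(\log 3)/K$ for every finite generating set. The constant has to depend on $N$, since a product of fewer than $N/2$ Nielsen generators fixes a basis element. Our proof gives no explicit value for it. The free subgroup comes from the following result.

\begin{theo}\label{acyl}
The action of $\Out$ on the free factor complex is acylindrical: for every $r$ there are $L$ and $R$ such that, for any two points at distance at least $L$, at most $R$ elements move both points by at most $r$.
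\end{theo}

For mapping class groups, short pseudo-Anosov elements and short free subgroups were found by Mangahas \cite{Man10,Man13} (see also Fujiwara \cite{Fuj08}), and acylindricity is due to Bowditch \cite{Bow08}. For $\Out$, the alternative has been extended to relative settings \cite{HM20,GH22}, without bounds on word length. The problem of uniform growth was raised by Clay and Pettet \cite{CP10}, and Bering obtained uniform free subgroups from pairs of linearly growing automorphisms \cite{Ber19}. Theorem \ref{acyl} strengthens the WPD property proved by Bestvina and Feighn \cite{BF14}; the case $r=0$ is due to Bestvina, Mann and Reynolds (see \cite{CFKM14}). Handel and Mosher proved a uniform lower bound for positive translation lengths on the free splitting complex, and conjectured one for relative free factor complexes \cite{HM25,HM26}. Corollary \ref{gap} proves the absolute case of that lower bound. Acylindricity does not by itself provide short loxodromic elements \cite{MO19}, and we construct them by a separate argument.

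Our main tool is a \emph{level function} attached to an automorphism $g$. It is a uniformly Lipschitz function on (part of) the free splitting graph, which increases by one under $g$. We construct it in Section \ref{sec-level}. In Section \ref{sec-ff} we show that, when $g$ has a filling lamination, it is also Lipschitz on the free factor graph, apart from an exceptional set. This set is small in the sense of Section \ref{sec-closed}. Short products of powers of $g$ and of elements in general position then move any given point far, which yields short fully irreducible elements (Section \ref{sec-short}). Acylindricity is proved in Section \ref{sec-acyl}, by ordering the elements that almost preserve a long segment. The qualitative alternative of \cite{Hor16} is used as an input.

\section{Review}

Throughout, \emph{bounded} and $O(1)$ refer to bounds depending only on $N$, unless stated otherwise.

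\subsection{Two hyperbolic graphs}

A \emph{free splitting} is a nontrivial minimal simplicial $F_N$-tree with trivial edge stabilizers. Its \emph{natural} vertices are those of valence at least three, and it has at most $3N$ orbits of natural edges. A \emph{sphere} is a free splitting with a single orbit of natural edges. The \emph{spheres of} a free splitting are obtained by collapsing all orbits of natural edges but one. We write $\|\alpha\|_T$ for translation length in a tree $T$.

Every point of $\partial F_N$ determines an end or a vertex of a given free splitting. So every edge partitions $\partial F_N$ into two nonempty clopen sets; we call this partition a \emph{wall}. Two walls \emph{cross} if the four intersections of their sides are nonempty. Two free splittings are \emph{compatible}, i.e.\ have a common refinement, if and only if their walls do not cross.

For an element or subgroup $A$ of $F_N$, let $Y_A$ be the set of spheres in which $A$ is elliptic. An element $\alpha\ne 1$ is \emph{simple} if $Y_\alpha\neq\emptyset$. The graphs $\FS$ and $\FF$ both have the spheres as vertices. Two spheres are adjacent in $\FS$ if they are compatible, and in $\FF$ if they lie in a common $Y_\alpha$ with $\alpha\ne1$. The graph $\FF$ is equivariantly quasi-isometric to the free factor complex \cite{KR14,GH22}. An automorphism is \emph{filling} if one of its attracting laminations is carried by no proper free factor.

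\begin{theo}\label{graphs}
\begin{enumerate}
\item \cite{HM13,HM19} The graph $\FS$ is hyperbolic, and its loxodromic elements are the filling ones.
\item \cite{BF14} The graph $\FF$ is hyperbolic, and geodesics of outer space project to uniform reparametrized quasi-geodesics. Its loxodromic elements are the fully irreducible ones. They are WPD; in particular, only finitely many elements move all points of an orbit of such an element by at most a given amount.
\item \cite{KR14} The map $\FS\to\FF$ is $1$-Lipschitz, and the image of a geodesic is at bounded Hausdorff distance from any geodesic with the same endpoints.
\end{enumerate}
\end{theo}

\begin{theo}[Breuillard--Fujiwara {\cite[Theorem 1.4]{BrF21}}]\label{closing}
For every $\delta$ there is $D$ with the following property. If $E$ is a finite set of isometries of a $\delta$-hyperbolic graph, and every vertex is moved by more than $D$ by some element of $E$, then $E\cup E^2$ contains a loxodromic element.
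\end{theo}

\subsection{Automorphisms}

For a set $\A$ of conjugacy classes of $F_N$, let $\Mc(\A)$ be its pointwise stabilizer in $\Out$.

\begin{theo}\label{autos}
\begin{enumerate}
\item \cite{HM20} The group $\IA$ is torsion-free. A conjugacy class of elements or of free factors, or a free factor system, which is periodic under $g\in\IA$ is fixed by $g$.
\item \cite{GL15} Strictly decreasing chains of groups of the form $\Mc(\A)$ have bounded length.
\item \cite{BFH00} An exponentially growing automorphism has a nonzero, bounded number of attracting laminations. Each is carried by a smallest free factor, unique up to conjugacy.
\item \cite{FH09,FH11} A polynomially growing automorphism of infinite order has a bounded power with two distinct lifts to $\mathrm{Aut}(F_N)$ that fix a common root-free element $c\neq 1$, each of which also fixes a point of $\partial F_N\smallsetminus\{c^{\pm\infty}\}$.
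\end{enumerate}
\end{theo}

In the last item, one takes a rotationless power and the two principal lifts associated to a linear edge of a completely split train track.

\subsection{Bounded cancellation}

Let $h:\Gamma\to T$ be an equivariant map between free splittings, injective or constant on each edge, where $T$ has a metric. Its \emph{volume} $V$ is the sum of the lengths of the images of the edges, one from each orbit. The image of a geodesic lies within $V$ of the geodesic joining the images of its endpoints \cite[Lemma 3.1]{BFH97}. Hence $h$ preserves medians, and projections to lines, up to an error of $V$.

\section{Level functions}\label{sec-level}

In this section we allow $N=2$. Let $g\in\IA$ be filling. All powers of $g$ are irreducible relative to a maximal proper invariant free factor system (possibly empty). So $g$ has a train track representative $f:T\to T$ on a free splitting whose vertex groups form this system, and all of whose vertices are natural \cite{BH92,FM15}. Here $T$ has covolume one, $f$ sends vertices to vertices and stretches edges by $\lambda>1$, and $f(\gamma x)=\Phi(\gamma)f(x)$ for a lift $\Phi$ of $g$. A segment is \emph{legal} if all iterates of $f$ are injective on it. Edges are legal, and legal segments extend to legal lines.

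The transition matrix is primitive, of size at most $3N$. After passing to a bounded power and changing the lift, we can assume that $g$ is \emph{normalized}, in the following sense.
\begin{itemize}
\item The image of every edge crosses every orbit of edges at least $10$ times. Thus $\lambda\ge10$, and all edges have length at least $10/\lambda$.
\item For some edge $e$, the path $f(e)$ crosses $e$ and another translate $\gamma_0e$, both positively, and $e$ is neither its first nor its last edge.
\end{itemize}
The line $\ell=\bigcup_n f^n(e)$ is a generic leaf of the only attracting lamination not carried by the vertex groups. So it is carried by no proper free factor. We identify $\ell$ with $\mathbb R$ so that $f(x)=\lambda x$; then $f^2(e)\supseteq[-10,10]$. Note that $\lambda$ is not bounded.

For $j\in\mathbb Z$, let $T_j=g^jT$, scaled to have covolume $\lambda^j$. Then $f$ gives equivariant maps $T_j\to T_{j-1}$ which are isometric on legal segments. We say that $\alpha\in F_N$ is \emph{long at level $j$} if its axis in $T_j$ contains a legal segment of length $10\lambda^j$. By bounded cancellation, the middle part of length $8\lambda^j$ survives in the axis at all lower levels. So $\alpha$ is then long at all levels $i\le j$, and $\|\alpha\|_{T_i}\ge\lambda^{j-1}$.

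Let $L$ be a line which is legal in some $T_m$, parametrized by arclength. For $j\le m$, projection to $L$ in $T_j$ gives a map $\pi^L_j:\partial F_N\to[-\infty,\infty]$. By bounded cancellation, these maps converge as $j\to-\infty$ to a map $\pi^L$ with
\[|\pi^L-\pi^L_j|\le\lambda^j.\]
The image of $\pi^L$ is dense, because every vertex of $L\subseteq T_j$ is a value of $\pi^L_j$. A wall \emph{cuts $L$ in $[a,b]$} if it separates $\{\pi^L<a\}$ from $\{\pi^L>b\}$. Walls of a splitting that cut $L$ in disjoint intervals correspond to distinct edges of the realization of $L$ in that splitting, occurring in the same order. The \emph{level} of a sphere $\Sigma$ is
\[t(\Sigma)=\inf\{j\in\mathbb Z\mid \text{some wall of $\Sigma$ cuts $\ell$ in }[-\lambda^j,\lambda^j]\}.\]

\begin{prop}\label{level}
\begin{enumerate}
\item The function $t$ is finite and $O(1)$-Lipschitz on $\FS$, and $t(g\Sigma)=t(\Sigma)+1$.
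\item If $h:\Gamma\to T_n$ has volume $V$, then every sphere $\Sigma$ of $\Gamma$ satisfies $t(\Sigma)\le\log_\lambda V+O(1)$.
\item If moreover $h$ is injective on edges and on the realization of $\ell$, then $t(\Sigma)=\log_\lambda V+O(1)$. In particular, the spheres of $T_j$ have level $j+O(1)$.
\end{enumerate}
\end{prop}

The first assertion recovers the lower bound of \cite{HM25} for translation lengths in $\FS$, whose proof also uses an increasing chain of free factors. We begin with an observation. Suppose that a wall $w$ cuts $\ell$ in $[-\lambda^j,\lambda^j]$, and that $\gamma\in F_N$ maps the segment $[-4\lambda^j,4\lambda^j]$ of $\ell\subseteq T_j$ into a legal line $L$, sending $0$ to $x$. Comparing projections in $T_j$ shows that
\begin{equation}\label{occ}
\gamma w\text{ cuts $L$ in }[x-3\lambda^j,x+3\lambda^j].
\end{equation}

\begin{lemma}\label{cut}
Suppose $t(\Sigma)\le j-3$. If $L$ is legal in $T_j$, then the interior of every edge of $L\subseteq T_j$ contains an interval in which a wall of $\Sigma$ cuts $L$. If $\alpha$ is long at level $j$, then $\Sigma\notin Y_\alpha$.
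\end{lemma}

\begin{proof}
The image in $T_{j-3}$ of an edge of $T_j$ contains a translate of $f^2(e)$, so (\ref{occ}) applies. For the second assertion, extend the long legal segment to a legal line $L$. The middle part of the segment contains an edge, and the corresponding wall separates the endpoints of $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
Equivariance follows from $\pi^\ell\circ\Phi=\lambda\pi^\ell$. Let $E_k$ be the set of all $\gamma\in F_N$ that map $[-4,4]\subseteq\ell\subseteq T$ into $\ell$, preserving orientation, with $|\gamma 0|\le\lambda^k$. Let $A_k$ be the smallest free factor containing $E_k$. We have $E_k\cup\Phi(E_k)\subseteq E_{k+1}$, and $\Phi^2(\gamma_0)\in E_3$. For some $k\in[3,N+3]$ we have $A_k=A_{k+1}$, hence $\Phi(A_k)=A_k$. Then $A_k$ contains all $\Phi^n(\gamma_0)$, whose axes contain $f^n(e)$. So $A_k$ carries $\ell$, and
\begin{equation}\label{fill}
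E_{N+3}\text{ is contained in no proper free factor.}
\end{equation}

Let $\Sigma,\Sigma'$ be compatible, and let a wall $w$ of $\Sigma$ cut $\ell$ in $[-1,1]$. In a common refinement, the edges whose walls cut $\ell$ in $[-\lambda^{N+4},\lambda^{N+4}]$ form a segment. By (\ref{occ}), it contains $\gamma w$ for all $\gamma\in E_{N+3}$. If it contained no edge of $\Sigma'$, then $E_{N+3}$ would fix a vertex of $\Sigma'$, contradicting (\ref{fill}). By equivariance, $t(\Sigma')\le t(\Sigma)+N+4$ for all compatible spheres. As $\FS$ is connected, it remains to prove (2) and (3) for one sphere of $\Gamma$. Note that $V\ge\lambda^n$.

For a point $p$ on the realization of $\ell$ in $\Gamma$, let $\rho(p)\in\ell$ be the projection of $h(p)$. Bounded cancellation gives $\rho(p)\le\rho(p')+V$ when $p\le p'$, and $|\rho(p)-\pi^\ell(\zeta)|\le2V$ when $p$ is the projection of $\zeta$. So the wall of an edge containing a point with $|\rho|\le V$ cuts $\ell$ in $[-4V,4V]$. This proves (2).

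For (3), pull back the metric, and let $\Sigma$ correspond to a natural edge of length at least $V/3N$. Suppose $t(\Sigma)\le j-3$, and let $I\subseteq\ell$ be an interval of length $V$. By Lemma \ref{cut}, at least $V\lambda^{-j}-2$ walls of $\Sigma$ cut $\ell$ in $I$. The corresponding natural edges lie on $\ell$ within $3V$ of $I$, so there are at most $21N$ of them. Hence $j\ge\log_\lambda V-O(1)$.
\end{proof}

For arbitrary automorphisms, we use subfactor projections as in \cite{BF14b}, and a twisting number in the spirit of \cite{CP12}.

\begin{prop}\label{gauge}
Every nontrivial element of $\IA$ has a bounded power $g$ with the following property. There are a nontrivial subgroup $A\subseteq F_N$, whose conjugacy class is $g$-invariant, and a real function $\theta$ on the spheres outside $Y_A$, such that $\theta(g\Sigma)=\theta(\Sigma)+1$, and $|\theta(\Sigma)-\theta(\Sigma')|=O(1)$ whenever $\Sigma,\Sigma'\notin Y_A$ are compatible.
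\end{prop}

\begin{proof}
In the exponential case, a bounded power fixes an attracting lamination. Let $A$ be the smallest free factor carrying it. The restriction to $A$ is filling and acts trivially on $H_1(A;\mathbb Z/3\mathbb Z)$, so a further bounded power has a level function $t$. For $\Sigma\notin Y_A$, the minimal $A$-subtree of $\Sigma$ is a free splitting of $A$. Let $\theta(\Sigma)$ be the least level of its spheres.

In the polynomial case, take $c$ and lifts $\Phi_1,\Phi_2$ fixing $\xi_1,\xi_2\ne c^{\pm\infty}$, as in Theorem \ref{autos}(4). The lifts differ by conjugation by a nontrivial power of $c$, so $\Phi_1^{-1}\xi_2=c^d\xi_2$ with $d\neq0$. Let $A=\langle c\rangle$. For $\Sigma\notin Y_A$, let $\theta(\Sigma)$ be the signed distance from the projection of $\xi_1$ to that of $\xi_2$ on the axis of $c$ in $\Sigma$, divided by $d\|c\|_\Sigma$. Applying $\Phi_1^{-1}$ gives $\theta(g\Sigma)=\theta(\Sigma)+1$. The same quantity computed in a refinement of $\Sigma$ differs by at most $1$.
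\end{proof}

\section{Closed sets of simple conjugacy classes}\label{sec-closed}

A set of simple conjugacy classes is \emph{closed} if it is the set of all simple classes fixed by some subgroup of $\IA$. It is \emph{proper} if it misses some simple class. Intersections of closed sets are closed, and the closure of a set $\A$ of simple classes is proper if and only if $\Mc(\A)$ is infinite. By Theorem \ref{autos}(2), there is a bound $c_0$ on the number of strict inclusions in a chain of closed sets. The classes that are elliptic in a given sphere have proper closure, since they are fixed by a twist of infinite order.

\begin{lemma}\label{noperiodic}
A fully irreducible automorphism preserves no nonempty proper closed set.
\end{lemma}

\begin{proof}
Suppose $\phi$ preserves such a set $Z$, and let $\alpha\in Z$. The infinite group $\Mc(Z)$ preserves each of the sets $\phi^nY_\alpha$, which have diameter at most one in $\FF$. This contradicts WPD.
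\end{proof}

The next lemma adapts the escape from subvarieties of Eskin, Mozes and Oh \cite{EMO05}.

\begin{lemma}\label{escape}
Suppose that $\langle S\rangle$ contains a fully irreducible element. Let $X_1,\dots,X_q$ be nonempty closed sets, and $Z_1,\dots,Z_q$ be proper closed sets. Then some $h\in\langle S\rangle$, of $S$-length bounded in terms of $N$ and $q$, satisfies $hX_i\not\subseteq Z_i$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples in which the $\nu$-th admits no $h$ of length at most $\nu$. Let $\mathcal L$ be an ultrapower of the lattice of closed sets; it has finite height. The group $H^*$ of sequences of words of bounded length acts on $\mathcal L$. A point with infinite orbit has more than $p$ translates by words of length at most $p$. So by Lemma \ref{noperiodic}, every element of $\mathcal L$ which is nonempty and proper has an infinite $H^*$-orbit.

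Finite unions of sets of the form $\{y\in\mathcal L^q\mid y\le z\}$ are stable under finite intersections, and satisfy the descending chain condition. So there is a smallest such union containing the $H^*$-orbit of $(X_1,\dots,X_q)$. Its finitely many maximal elements are permuted by $H^*$, and each of them dominates a point of the orbit. Hence none of their coordinates is proper. But the orbit is contained in $\bigcup_i\{y\mid y_i\le Z_i\}$, a contradiction.
\end{proof}

We will need a uniform criterion for properness. Write $\|\A\|_\Sigma=\sum_{\alpha\in\A}\|\alpha\|_\Sigma$, where edges of $\Sigma$ have length one.

\begin{prop}\label{rigid}
Let $\A$ be a finite set of conjugacy classes with $\Mc(\A)$ finite. The spheres $\Sigma$ with $\|\A\|_\Sigma\le k$ are covered by balls of $\FS$ whose number and radii are bounded in terms of $N$ and $k$.
\end{prop}

\begin{proof}
In this proof, bounds may depend on $k$. The group $\Mc(\A)$ embeds in $\mathrm{GL}_N(\mathbb Z/3\mathbb Z)$, and $\|\A\|_\Sigma\ge1$ for every sphere. Given two spheres $\Sigma,\Sigma'$ as in the statement, it suffices to find $\phi\in\Mc(\A)$ with $d_{\FS}(\Sigma,\phi\Sigma')$ bounded.

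If $\Sigma$ and $\Sigma'$ are not compatible, their Guirardel core \cite{Gui05} is a cocompact CAT(0) square complex. Its hyperplanes correspond to the walls of $\Sigma$ and $\Sigma'$, and its squares to the crossing pairs of walls. The quotient $Q$ is a complex of groups, with finitely generated vertex groups $G_v$ and trivial edge groups. It has two hyperplanes. These are embedded finite trees, whose leaves are the midpoints of the \emph{free} edges (those lying in a single square). Let $i(\Sigma,\Sigma')$ be the number of squares of $Q$. Since disjoint tracks define walls that do not cross, two tracks meeting in $p$ points define spheres with $i\le p$. Represent $\A$ by geodesic edge loops in $Q$. They use at most $2k$ edges, which we call \emph{marked}.

\paragraph*{Removing unmarked free edges.}
Collapsing a square from a free edge dual to $\Sigma$ cuts the hyperplane of $\Sigma'$ into two tracks. Each of them cuts off one of the four nonempty subsets of $\partial F_N$ determined by the square, so they define spheres $\Sigma'_1,\Sigma'_2$. A single fold transforms the splitting dual to both tracks into $\Sigma'$, so $\Sigma'_1$ is compatible with $\Sigma'$. Also $i(\Sigma,\Sigma'_1)<i(\Sigma,\Sigma')$, which gives the familiar bound $d_{\FS}\le i+1$ by induction.

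If the free edge is unmarked, then $\|\A\|_{\Sigma'_1}+\|\A\|_{\Sigma'_2}\le\|\A\|_{\Sigma'}$, so $\|\A\|_{\Sigma'_1}<\|\A\|_{\Sigma'}$. The same holds with $\Sigma$ and $\Sigma'$ exchanged. After replacing one of the spheres by a neighbor at most $2k$ times, either they are compatible and we are done, or all free edges of their core are marked.

\paragraph*{Finding a surface.}
The two hyperplanes now have at most $2k$ leaves. So, if $n_\epsilon$ is the number of squares at an edge $\epsilon$, then $\sum_\epsilon|n_\epsilon-2|$ is bounded. Let $Q_0$ be the union of the marked edges and of those with $n_\epsilon\ne2$. Call a vertex \emph{regular} if it has trivial group and degree four, and is not in $Q_0$. Counting cells gives
\[1-N=\sum_v\Big(\chi(G_v)-\frac{\deg v}4\Big)+\sum_\epsilon\frac{n_\epsilon-2}4 .\]
Regular vertices contribute zero to the first sum. Any other vertex outside $Q_0$ has nontrivial group or degree at least five, so it contributes at most $-\deg v/20$. The boundedly many vertices of $Q_0$ contribute at most $1-\deg v/4$. Therefore the nonregular vertices have bounded total degree.

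Cut $Q$ along $Q_0$, and remove small neighborhoods of the nonregular vertices. We get a compact flat surface $P$, possibly disconnected, whose boundary has boundedly many sides and meets every component. By the Gauss--Bonnet formula, $P$ has boundedly many possible topological types. Each hyperplane meets $P$ in a system of boundedly many disjoint arcs. Up to homeomorphisms fixing $\partial P$ pointwise, there are boundedly many such systems with given endpoints. So some homeomorphism fixing $\partial P$ moves the system of $\Sigma'$ to one having boundedly many intersections with the system of $\Sigma$.

Extend it by the identity to an automorphism of the complex of groups $Q$. It fixes the loops representing $\A$, so it induces an element $\phi\in\Mc(\A)$, and $i(\Sigma,\phi\Sigma')$ is bounded.
\end{proof}

\section{Level functions and the free factor graph}\label{sec-ff}

Let $g\in\IA$ be filling and normalized, with the notation of Section \ref{sec-level}.

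\begin{prop}\label{key}
There is a $g$-invariant proper closed set $Z$ such that, for every simple class $\alpha\notin Z$ and every $\Sigma\in Y_\alpha$, the class $\alpha$ is long at level $t(\Sigma)-O(1)$. Consequently, $t$ varies by $O(1)$ on $Y_\alpha$.
\end{prop}

The last sentence follows from Lemma \ref{cut}. If $g$ is fully irreducible, then $Z$ is empty by Lemma \ref{noperiodic}, and we obtain the following.

\begin{cor}\label{gap}
If $g$ is fully irreducible, then $t$ is $O(1)$-Lipschitz on $\FF$. Hence the stable translation lengths of all fully irreducible elements on $\FF$ are bounded below by a positive constant depending only on $N$.\qed
\end{cor}

To prove Proposition \ref{key}, we place any class that violates its conclusion in a subgroup whose generators remain short through many consecutive levels. Proposition \ref{rigid} will then apply.

\paragraph*{Unfolding.}
We use Whitehead's algorithm, much as in \cite{BF14}. Fix a level $n$, and blow up the vertex groups of $T_n$ to get a tree $G$ with free action and a collapse map $G\to T_n$. Let $B\ne1$ be a finitely generated subgroup which is elliptic in a sphere $\Sigma$. Starting from $\Gamma=G$, we construct trees $\Gamma$ with free action and equivariant maps $\Gamma\to G$ sending edges to edges. We stop when $\Sigma$ is compatible with $\Gamma$, or when the minimal subtree of $B$ misses an orbit of edges.

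If neither holds, the edges of $\Gamma$ that cross a given wall $w$ of $\Sigma$ form a nonempty finite subtree. Let $v$ be a leaf of this subtree and $\epsilon$ its edge at $v$. Each other direction at $v$ lies entirely on one side of $w$, and this divides these directions into two nonempty sets $D,D'$. Split $v$ and $\epsilon$ equivariantly into two copies, one for $D$ and one for $D'$. A line that embeds in $G$ still does so after this move, unless it takes a translate of a turn between $D$ and $D'$.

Such a turn crosses a wall of $\Sigma$, so the minimal subtree of $B$ always embeds in $G$. Each move adds an orbit of edges, so the process stops. After adding an orbit of collapsed edges if necessary, the final tree has a sphere in which $B$ is elliptic.

\begin{lemma}\label{small}
Let $B$ be a proper free factor whose minimal subtree in $T_n$ has covolume at most $k\lambda^n$. Then no element of $B$ is long at level $n+k'$, where $k'$ depends only on $N$ and $k$.
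\end{lemma}

\begin{proof}
Unfold using any $\Sigma\in Y_B$. Before the last move, the minimal subtree of $B$ meets all orbits of edges. So the final map to $T_n$ has volume at most $(k+1)\lambda^n$. By Proposition \ref{level}(2), some sphere in $Y_B$ has level at most $n+\log_\lambda(k+1)+O(1)$. Apply Lemma \ref{cut}.
\end{proof}

A free factor $B$ is \emph{$k$-legal at level $n$} if it acts on a tree with trivial edge stabilizers and at most $k$ orbits of edges, which maps $B$-equivariantly to $T_n$, each edge being sent to a legal segment or a point. It is then $k$-legal at all lower levels.

\begin{lemma}\label{legal}
There is a bounded $k_0$ such that, if $\Sigma\in Y_\alpha$, $t(\Sigma)\ge k_0$, and $\alpha\neq1$ is not long at level $0$, then $\alpha$ lies in a proper free factor which is $3N$-legal at level $0$.
\end{lemma}

\begin{proof}
Choose a bounded $j$ with $\lambda^j\ge8N$. Let $\mathcal U$ be the set of nontrivial elements $\Phi^j(\gamma'\gamma^{-1})$ with $\gamma,\gamma'\in E_{N+3}$. By (\ref{fill}) and Serre's lemma, there is no sphere in which all elements of $\mathcal U$ are elliptic. The axis of $\gamma'\gamma^{-1}$ contains the convex hull of $\gamma[-4,4]\cup\gamma'[-4,4]$. So the axes of $\mathcal U$ in $T_0$ are legal, and each of their segments of length $64N$ has a translate in $[-2\lambda^{j+N+3},2\lambda^{j+N+3}]\subseteq\ell$. Let $k_0=j+N+5$.

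Unfold with $B=\langle\alpha\rangle$ and $n=0$. We claim that the axes of $\mathcal U$ embed in $G$ at every stage. Suppose that this holds for $\Gamma$. These axes cross all orbits of natural edges, so the natural edges of $\Gamma$ map monotonically onto legal segments or points of $T_0$. If the process does not stop at $\Gamma$, then the axis of $\alpha$ also crosses all of them, so the volume of $\Gamma\to T_0$ is at most $30N$.

Suppose that a translate $L$ of an axis of $\mathcal U$ takes a turn between $D$ and $D'$ at $v$, and let $x$ be the image of $v$ in $T_0$. By bounded cancellation, $w$ separates $\{\pi^L_0<x-30N\}$ from $\{\pi^L_0>x+30N\}$. Translating the segment of length $64N$ centered at $x$ into $\ell$, we get $t(\Sigma)\le j+N+4$. This contradiction proves the claim.

Thus the natural edges of the final tree are legal or collapsed, and the axis of $\alpha$ misses an orbit of them. Remove this orbit, and take the stabilizer of the component containing the axis.
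\end{proof}

\begin{lemma}\label{descent}
If $B$ is $k$-legal at level $n$ and not elliptic in $T_n$, then its minimal subtree in $T_n$ has a simplicial structure with at most $k+3N+1$ orbits of edges, all legal.
\end{lemma}

\begin{proof}
Let $\Gamma\to T_n$ be as in the definition. Project the images of the vertices of $\Gamma$ to the minimal subtree, and add these points (at most $k+1$ orbits) to its natural vertices. Any other point of the minimal subtree separates the projections of the endpoints of some edge of $\Gamma$. The turn at that point is therefore legal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $k_1=3N+N(3N+1)$. Call a subgroup \emph{short on} an interval $I\subseteq\mathbb Z$ if it is generated by at most $N$ elements, such that every product $\gamma$ of one or two of them satisfies $\|\gamma\|_{T_i}\le40k_1\lambda^i$ for all $i\in I$. Let $Z_m$ be the closure of the set of simple classes that meet a subgroup which is short on $[-m,0]$.

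We first show that $Z_m$ is proper for some bounded $m$. By the chain condition, at most $c_0$ subgroups $B_1,B_2,\dots$ suffice to obtain $Z_m$ as a closure. Let $\A$ consist of the corresponding products $\gamma$. If $\Sigma_i$ is the sphere of a longest edge of $T_i$, then $\|\A\|_{\Sigma_i}=O(1)$ and $t(\Sigma_i)=i+O(1)$ for $-m\le i\le0$. When $m$ exceeds a bound, Proposition \ref{rigid} shows that $\Mc(\A)$ is infinite. Let $\phi\ne1$ belong to $\Mc(\A)\cap\IA$. Under the iterates of $\phi$, the generators of $B_j$ and their pairwise products keep constant translation lengths in a Cayley tree. So the tuple of generators has finitely many images up to simultaneous conjugation. Hence every class that meets $B_j$ is periodic, and thus fixed by $\phi$. This shows that $Z_m$ is proper.

We have $Z_{m+1}\subseteq Z_m\cap g^{-1}Z_m$. By the chain condition, there is a bounded $m$ for which $Z:=Z_m=Z_{m+1}$ is proper. Then $gZ\subseteq Z$, and so $gZ=Z$.

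Let $m'=m+k'$, where $k'$ is given by Lemma \ref{small} for $k=10k_1$. By equivariance, it suffices to prove that $\alpha\in Z$ whenever some $\Sigma\in Y_\alpha$ has level $k_0$ and $\alpha$ is not long at level $-Nm'$. This is clear if $\alpha$ is elliptic in $T$. Otherwise, start with the free factor $B$ given by Lemma \ref{legal} and with $n=0$, and apply Lemma \ref{descent} at level $n-m'$. If one of the resulting edges has length at least $10\lambda^{n-m'}$, then the axis of $\alpha$ avoids its orbit. In that case, replace $B$ by the stabilizer of the complementary component containing this axis, replace $n$ by $n-m'$, and repeat.

The rank drops each time. After fewer than $N$ replacements, we reach a proper free factor $B\ni\alpha$ which is $k_1$-legal at some level $n$, and has covolume at most $10k_1\lambda^{n-m'}$ in $T_{n-m'}$. By Lemma \ref{small}, none of its elements is long at a level $i\ge n-m$. Since $B$ is $k_1$-legal, it has a basis whose elements move a base vertex of its tree across at most $2k_1$ edges. For $i\le n$, a product of at most two of them is therefore elliptic in $T_i$, or has a fundamental domain on its axis made of at most $4k_1$ legal segments. So $B$ is short on $[n-m,n]$, and $\alpha\in g^nZ=Z$.
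\end{proof}

\section{Short fully irreducible automorphisms}\label{sec-short}

\begin{theo}\label{short}
If $H=\langle S\rangle$ contains a fully irreducible element, then it contains one of bounded $S$-length.
\end{theo}

Given $g,h_1,\dots,h_k\in\Out$ and $\mathbf n\in\{1,\dots,M\}^k$, we write
\[u_j=h_1g^{n_1}\cdots h_{j-1}g^{n_{j-1}}h_j,\qquad w=u_kg^{n_k}.\]

\begin{lemma}\label{exponents}
Let $g,A,\theta$ be as in Proposition \ref{gauge}, let $\Sigma$ be a sphere, and assume $M>k(2E+1)$. There is $\mathbf n$ such that, for every $j$, either one of $u_j^{-1}\Sigma$ and $u_j^{-1}w\Sigma$ lies in $Y_A$, or their values under $\theta$ differ by more than $E$.
\end{lemma}

\begin{proof}
Write $w=u_jg^{n_j}w'$, where $u_j$ and $w'$ do not involve $n_j$. When defined, the difference equals $n_j+\theta(w'\Sigma)-\theta(u_j^{-1}\Sigma)$. So the condition for $j$ fails for a proportion at most $(2E+1)/M$ of all $\mathbf n$.
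\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
We can assume that $S$ is finite. Since $H\cap\IA$ is generated by words of bounded length, we can also assume that $H\subseteq\IA$. Let $D$ be an integer for which Theorem \ref{closing} applies to both $\FS$ and $\FF$. Let $C$ bound the constants in Propositions \ref{gauge} and \ref{key}. Put $E=CD$, $k=(D+1)c_0+1$, and fix a bounded $M>k(2E+1)$.

\paragraph*{A short filling element.}
Apply Proposition \ref{gauge} to a nontrivial generator, obtaining $g,A,\theta$. Choose a simple class $\beta$ with $Y_A\subseteq Y_\beta$. We choose $h_1,\dots,h_k$ successively so that, for all $\mathbf n$ and all $I\subseteq\{1,\dots,j-1\}$, the class $u_j\beta$ lies outside the closure of $\{u_i\beta\mid i\in I\}$ whenever this closure is proper. These are boundedly many conditions, so by Lemma \ref{escape} the $h_j$ can be taken of bounded length. By the chain condition, a sphere belongs to $u_jY_A$ for at most $c_0$ indices $j$.

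Given $\Sigma$, choose $\mathbf n$ by Lemma \ref{exponents}. A path of length at most $D$ from $\Sigma$ to $w\Sigma$ in $\FS$ would meet $u_jY_A$ for every $j$, which would give $k\le(D+1)c_0$. So every sphere is moved by more than $D$ by a word of bounded length. By Theorem \ref{closing}, some word of bounded length is loxodromic on $\FS$, hence filling.

\paragraph*{A short fully irreducible element.}
Now let $g$ be a normalized bounded power of this word, let $A=F_N$ and $\theta=t$, and let $Z$ be given by Proposition \ref{key}. Applying Lemma \ref{escape} to choose their inverses, we find new elements $h_j$ of bounded length such that, for all $\mathbf n$ and all $I\subseteq\{1,\dots,j-1\}$, the set $\bigcap_{i\in I}u_iZ$ is either empty or not contained in $u_jZ$. A simple class then belongs to $u_jZ$ for at most $c_0$ indices $j$.

Given $\Sigma$, choose $\mathbf n$ by Lemma \ref{exponents}. Suppose that a path of length at most $D$ joins $\Sigma$ to $w\Sigma$ in $\FF$. For each $j$, the function $t\circ u_j^{-1}$ changes by more than $C$ along one of its edges. By Proposition \ref{key}, the simple class defining that edge lies in $u_jZ$. This gives $k\le Dc_0$, a contradiction. By Theorem \ref{closing}, some word of bounded length is loxodromic on $\FF$, hence fully irreducible.
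\end{proof}

\section{Acylindricity}\label{sec-acyl}

In this section we prove Theorem \ref{acyl}. We first dispose of the elements that are not fully irreducible.

\begin{lemma}\label{reducible}
For every $r$ there is $L$ such that every nontrivial $v\in\IA$ which moves two $L$-distant vertices of $\FF$ by at most $r$ is fully irreducible.
\end{lemma}

\begin{proof}
Suppose that $v$ is not fully irreducible. After taking a bounded power, we have $A$ and $\theta$ as in Proposition \ref{gauge}. Let $Y=Y_A$ if this set is nonempty; otherwise let $Y=Y_B$ for a $v$-invariant proper free factor $B$. Then $Y$ is nonempty and $v$-invariant, it has diameter at most one in $\FF$, and $\theta$ is defined outside $Y$. Let $\delta$ be a hyperbolicity constant for $\FS$. Fix $n>4\delta C$, where $C$ is the Lipschitz constant of $\theta$.

One of the two vertices, say $\Sigma$, is at distance at least $(L-1)/2$ from $Y$ in $\FF$. Let $\Sigma'\in Y$ be closest to $\Sigma$ in $\FS$, and consider the geodesic quadrilateral $\Sigma,\Sigma',v^n\Sigma',v^n\Sigma$ in $\FS$. By Theorem \ref{graphs}(3), when measured in $\FF$, the side $[\Sigma',v^n\Sigma']$ stays within $O(1)$ of $Y$, and the side $[\Sigma,v^n\Sigma]$ stays within $nr+O(1)$ of $\Sigma$. If $L$ is large, some vertex $z\in[\Sigma,\Sigma']$ is therefore more than $4\delta$ away from $Y$ and from these two sides. So in $\FS$ it is $2\delta$-close to $v^n[\Sigma,\Sigma']$. Comparing distances to $Y$ gives $d_{\FS}(z,v^nz)\le4\delta$. A geodesic from $z$ to $v^nz$ avoids $Y$, so $n=\theta(v^nz)-\theta(z)\le4\delta C$, a contradiction.
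\end{proof}

\paragraph*{The setting.}
Fix $r$ and $R\ge2$. Suppose given a sequence, indexed by $\nu$, of pairs $x,y\in\FF$ with $d(x,y)\to\infty$, together with distinct elements $v_1,\dots,v_R\in\IA$ moving both $x$ and $y$ by at most $r$. As $\IA$ has finite index, Theorem \ref{acyl} will follow if we bound $R$ in terms of $N$ and $r$. From now on, $O(1)$ may depend on $N$ and $r$, but on nothing else. We fix a nonprincipal ultrafilter and omit $\nu$ from the notation; each assertion is meant for almost every $\nu$. Let $\mathcal V$ be the group generated by the sequences $v_i$, modulo equality almost everywhere. By Lemma \ref{reducible}, its nontrivial elements are fully irreducible.

Let $g$ be a normalized bounded power of a nontrivial $v_i$. We use the notation of Section \ref{sec-level}; the action on $T$ is now free. Let $\Sigma_0$ be a sphere of $T$, and $\Sigma_j=g^j\Sigma_0$. The trees $T_j$ lie on a $g$-invariant geodesic of outer space, so the $\Sigma_j$ lie on a uniform quasi-axis of $g$ in $\FF$. The translation length of $g$ is $O(1)$, and is bounded below by Corollary \ref{gap}. Hence $x$ and $y$ are within $O(1)$ of this quasi-axis. After reindexing, they are within $O(1)$ of $\Sigma_{\pm4m}$, where $m\to\infty$.

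Each $v\in\mathcal V$ moves $x$ and $y$ by an amount that is bounded independently of $\nu$. By hyperbolicity, there is an integer $s(v)$, independent of $\nu$, such that
\begin{equation}\label{shift}
d_{\FF}(v^{\pm1}\Sigma_j,\Sigma_{j\pm s(v)})=O(1)\qquad\text{for }|j|\le2m.
\end{equation}
By Corollary \ref{gap}, the spheres of $v^{\pm1}T_j$ then have level $j\pm s(v)+O(1)$. Also, for some $c>0$ depending only on $N$ and $r$,
\begin{equation}\label{drift}
s(v_i^{-1}v_j)=O(1),\qquad |s(v^n)|\ge cn-O(1)\quad\text{for all $v\ne1$ and $n\ge1$}.
\end{equation}
Capital letters will denote lifts to $\mathrm{Aut}(F_N)$ of elements of $\mathcal V$.

\paragraph*{Images of leaves.}
A \emph{leaf} is a line of the attracting lamination of $g$. Leaves are legal at all levels.

\begin{lemma}\label{leaves}
If $L$ is a leaf and $V$ is a lift of $v\in\mathcal V$, then $VL$ is legal in $T_m$.
\end{lemma}

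\begin{proof}
The set of orbits of turns crossed by $f^n$-images of edges increases with $n$ until it stabilizes, which happens after boundedly many steps. A leaf segment of length $10\lambda^i$ lies in the image of two consecutive edges of $T_{i+1}$. Hence there is a bounded $k$ such that, if an element is long at level $i+k$, its axis in $T_i$ contains a translate of every leaf segment of length $10\lambda^i$.

Consider the directed graph whose vertices are the oriented edges of $T/F_N$ and whose arrows are the legal turns. It is not a single cycle, so a shortest cycle misses a vertex. This gives a legal loop $z$ crossing some edge at most once. Then $z$ is simple, and $Y_z$ is within $O(1)$ of $\Sigma_0$ in $\FF$.

Let $s=s(v)$. Choose $i=m-s+O(1)$ so that the spheres of $V^{-1}T_m$ have level at most $i-3$. By (\ref{shift}) and Proposition \ref{key}, we can choose $j=m+O(1)$, with $j\ge m$, so that $\beta=v^{-1}g^jz$ is long at level $i+k$. By Lemma \ref{cut}, each edge of $L\subseteq T_i$ gives a wall of $V^{-1}T_m$ cutting $L$. Any turn of $L$ in $V^{-1}T_m$ lies between the walls given by two consecutive edges. Some conjugate of $\beta$ has an axis in $T_i$ that contains the segment of length $10\lambda^i$ centered between these two edges. This conjugate crosses both walls, so its axis in $V^{-1}T_m$ takes the turn. Thus every turn of $VL$ in $T_m$ is taken by a conjugate of $g^jz$, and is legal.
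\end{proof}

Like every infinite subshift, the lamination has a pair of asymptotic leaves. Fix distinct leaves $L,L'$ with a common end. Orient $L$ towards that end, and let $\omega$ be the other end of $L'$. For each lift $V$, put $\pi_V=\pi^{VL}$, where the origin of $VL$ is chosen so that $\pi_V(V\omega)=0$. We write $\pi$ when $V$ is the identity.

\begin{lemma}\label{monotone}
There is $k=O(1)$ such that, for all $\zeta,\zeta'\in\partial F_N$ and $|j|\le m/2$,
\begin{align*}
\pi(\zeta')-\pi(\zeta)\ge\lambda^{j+k}&\ \Longrightarrow\ \pi_V(V\zeta')-\pi_V(V\zeta)\ge\lambda^{j+s(v)},\\
\pi_V(V\zeta')-\pi_V(V\zeta)\ge\lambda^{j+k}&\ \Longrightarrow\ \pi(\zeta')-\pi(\zeta)\ge\lambda^{j-s(v)}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the sphere of a longest edge of $T_{j+s(v)}$. Then $t(v^{-1}\Sigma)\le j+O(1)$. For suitable $k$, Lemma \ref{cut} gives $9N$ walls of $v^{-1}\Sigma$ that cut $L$ in disjoint intervals between $\pi(\zeta)$ and $\pi(\zeta')$. So in $T_{j+s(v)}$, the projection of $V\zeta'$ to $VL$ exceeds that of $V\zeta$ by at least $3\lambda^{j+s(v)}$. This gives the first implication. The second is proved in the same way, since $VL$ is legal in $T_m$.
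\end{proof}

\paragraph*{Boundedly many branching rays.}
We next show that a definite proportion of the lines $V_iL$ agree on a long range of scales. Finiteness of asymptotic pairs is a standard tool for automorphisms of subshifts \cite{DDMP16}, and greedy folding is used for a related finiteness statement in \cite{BGH22}.

\begin{lemma}\label{window}
There are sequences of integers $b$ and $p$, with $|b|\le m/4$ and $p\to\infty$, and lifts $V_i$ of at least $R/O(1)$ of the $v_i$, such that the functions $\pi_{V_i}$, truncated to take values in $[0,\lambda^{b+p}]$, differ by at most $\lambda^{b-p}$.
\end{lemma}

\begin{proof}
Let $(\Gamma_u)$ be the greedy folding path guided by $T_m\to T_{-m}$ \cite{BF14}: at each time $u$, all turns that are identified in $T_{-m}$ are folded at unit speed. The covolume decreases at speed at most $6N$. Start with arbitrary lifts $V_i$. The lines $V_iL$ and $V_iL'$ embed at all times, and share a ray. Let $x_i(u)\in\Gamma_u$ be the origin of this ray, and $\tau_i(u)$ the ordered turn along which the two lines leave it. Up to some time $u_i$, this turn is being folded and $x_i$ moves backwards along $V_iL$ at unit speed. Afterwards $x_i$ does not move. By bounded cancellation, the coordinate of $x_i(u)$ on $V_iL$ has absolute value at most $2\vol(\Gamma_u/F_N)$.

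As $R$ is fixed, we can find a time interval $[u',u]$ containing no $u_i$, along which the covolume decreases from $\lambda^{a'}$ to $\lambda^a$, where $-m/4\le a<a'\le m/4$ and $a'-a\to\infty$. We claim that, after keeping a proportion $1/O(1)$ of the indices and changing the lifts, the lines $V_iL$ share a positively oriented segment in $\Gamma_u$, of length $\lambda^{a'-O(1)}$, which starts at the common point $x_i(u)$. The lemma follows, with $b$ the integer part of $(a+a')/2$.

Suppose first that $u_i<u'$ for at least half of the indices. Every loop in $\Gamma_{u'}/F_N$ has length at least $\lambda^{a'-O(1)}$. This is clear if it crosses a longest edge. Otherwise, it is elliptic in a sphere of level $a'+O(1)$ by Proposition \ref{level}(3). It is then long at level $a'-O(1)$ by Proposition \ref{key}, so it has the required length even in $T_{-m}$. Hence balls of some radius $\lambda^{a'-O(1)}$ embed in the quotient, and there are boundedly many orbits of segments of that length starting at a natural vertex. The claim follows, since $x_i(u')$ is such a vertex and maps to $x_i(u)$.

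Suppose now that $u_i>u$ for at least half of the indices. There are boundedly many orbits of turns at natural vertices of $\Gamma_u$, so we can assume that all $\tau_i(u)$ are equal. We show that they are equal at all earlier times. Distinct turns that are being folded remain distinct for a short while, because all directions in a gate are folded by the same amount. So it suffices to show that $\tau_i(u_0)=\tau_j(u_0)$ implies equality at time $u_0-\varepsilon$, for all small $\varepsilon$. Little volume is lost during this time. So each of the two edges of the turn contains a point with a unique preimage in $\Gamma_{u_0-\varepsilon}$. The segment joining these two preimages contains exactly one turn that is being folded, and this turn is both $\tau_i(u_0-\varepsilon)$ and $\tau_j(u_0-\varepsilon)$.

In particular, the points $x_i(u')$ coincide. The lines therefore share the segment from $x_i(u)$ to the image of $x_i(u')$, whose length is $u-u'\ge(\lambda^{a'}-\lambda^a)/6N$.
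\end{proof}

\paragraph*{End of the proof of Theorem \ref{acyl}.}
We conclude by a variant of H\"older's argument for free actions on the line. Call a sequence of numbers \emph{negligible} if its absolute value is at most $\lambda^{b-q}$ for every constant $q$. Let $\Omega_V$ be the set of sequences $\zeta$ in $\partial F_N$ with $\lambda^{b-q}\le\pi_V(\zeta)\le\lambda^{b+q}$ for some constant $q$. Write $\zeta\preceq\zeta'$ if $\pi_V(\zeta)-\pi_V(\zeta')$ is negative or negligible. This is a total preorder on $\Omega_V$, with no least or greatest element. We write $\Omega$ when $V$ is the identity.

Apply Lemma \ref{monotone}, both to pairs $(\omega,\zeta)$ and to pairs in $\Omega$. It shows that $V$ is an isomorphism of preordered sets from $\Omega$ to $\Omega_V$, and that $\log_\lambda\pi_V(V\zeta)=\log_\lambda\pi(\zeta)+s(v)+O(1)$ on $\Omega$. Let $V_1,\dots,V_{R'}$ be given by Lemma \ref{window}. The preordered sets $\Omega_{V_i}$ coincide, so the group $\mathcal W$ generated by the elements $U_i=V_1^{-1}V_i$ preserves $(\Omega,\preceq)$.

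Let $W\in\mathcal W$, with outer class $w$. Then $\Omega_W=\Omega$ as preordered sets. Given $\zeta\in\Omega$, choose $\zeta^-\prec\zeta\prec\zeta^+$. The median of these three points in $T_{-m}$ is the projection of $\zeta$ both to $L$ and to $WL$. It follows that $\pi_W-\pi$ is constant on $\Omega$, up to a negligible error. Both functions are positive on $\Omega$, and take values below $\lambda^{b-q}$ for every $q$. So the constant is negligible, and
\begin{equation}\label{scale}
\log_\lambda\pi(W\zeta)=\log_\lambda\pi(\zeta)+s(w)+O(1)\qquad\text{for all }\zeta\in\Omega.
\end{equation}

We claim that if $W\zeta\succeq\zeta$ for one $\zeta\in\Omega$, then this holds for all $\zeta\in\Omega$. If $w=1$, then $W$ is inner, so $\pi_W(W\zeta)=\pi(\zeta)$ and the claim is clear. If $w\ne1$, we have $W^n\zeta\succeq\zeta$ for all $n\ge1$. By (\ref{drift}) and (\ref{scale}), this forces
\begin{equation}\label{positive}
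s(w^n)\ge cn-O(1).
\end{equation}
Then every $\zeta'\in\Omega$ satisfies $W^n\zeta'\succ\zeta'$ for large $n$, hence $W\zeta'\succ\zeta'$.

Fix $\zeta_0\in\Omega$, and reorder the $U_i$ so that $U_1\zeta_0\preceq\dots\preceq U_{R'}\zeta_0$. We can assume $R'\ge2$. The elements $W_i=U_i^{-1}U_{i+1}$ have nontrivial outer classes, and $W_i\zeta_0\succeq\zeta_0$. Let $W$ be one of them for which $W\zeta_0$ is least. Applying the claim to $W^{-1}W_i$ gives $W_i\zeta\succeq W\zeta$ for all $i$ and $\zeta$. Therefore
\[U_1^{-1}U_{R'}\zeta_0=W_1\cdots W_{R'-1}\zeta_0\succeq W^{R'-1}\zeta_0 .\]
By (\ref{drift}), (\ref{scale}) and (\ref{positive}), we get $c(R'-1)=O(1)$. Hence $R=O(1)$.\qed

\section{Proof of Theorem \ref{main}}

If $H$ virtually fixes the conjugacy class of a proper free factor, then $H\cap\IA$ fixes it, by Theorem \ref{autos}(1). Otherwise $H$ contains a fully irreducible element \cite{Hor16}, and Theorem \ref{short} provides one, say $\phi$, of bounded length. If every element of $S$ preserves the pair of fixed points of $\phi$ in $\partial\FF$, then $H$ is virtually cyclic by WPD.

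In the remaining case, some conjugate $\psi=s\phi s^{-1}$ with $s\in S$ has a different pair of fixed points, and we argue as in \cite{Fuj08}. The elements $\phi$ and $\psi$ have the same stable translation length $\tau$, which is bounded below by Corollary \ref{gap}. Let $L$ and $R$ be the acylindricity constants for a sufficiently large bounded $r$. Suppose that the quasi-axes of $\phi$ and $\psi$ fellow travel for a length exceeding $L+2R\tau+O(1)$. After replacing $\psi$ by its inverse if necessary, the elements $\phi^{-i}\psi^i$ with $0\le i\le R$ move two $L$-distant points by at most $r$. Two of them then coincide, so $\phi$ and $\psi$ have a common power, a contradiction.

So each quasi-axis projects to a set of diameter $O(\tau)$ on the other. For a bounded $n$, the length $n\tau$ is much larger than both this diameter and the hyperbolicity constant. By the usual ping-pong argument, $\phi^n$ and $\psi^n$ freely generate a group whose orbit maps to $\FF$ are quasi-isometric embeddings. Its nontrivial elements are loxodromic, hence fully irreducible, and its two generators have bounded $S$-length.\qed

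\end{document}
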